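\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\near}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\re}{Re}

\title{Positivity of Holonomic Sequences Is Decidable for\\ Generic Initial Values and Undecidable in General}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

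\begin{abstract}
We consider linear recurrences of any order whose coefficients are rational functions, the trailing coefficient having no zero in $\N$. We characterize those that have an open set of ultimately positive solutions. For normalized third-order recurrences the characterization becomes an explicit inequality between the coefficients. This completes a sufficient condition of Hagihara and settles the accompanying conjecture, which is true in one range and false outside it. We also give a procedure that decides positivity for all initial values outside an algebraic hypersurface, with no assumption on the order or on the characteristic roots.

Some exceptional set is unavoidable: we prove that the Positivity Problem and the Ultimate Positivity Problem for holonomic sequences are undecidable. This holds already for the integer solutions of one fixed recurrence with coefficients in $\Z[x]$.
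\end{abstract}

\section{Introduction}

A real sequence $f$ indexed by $\N=\{0,1,\dots\}$ is \emph{holonomic} of order $r$ if it solves a recurrence
\begin{equation}\label{eq:rec}
f(n+r)=P_{r-1}(n)f(n+r-1)+\dots+P_0(n)f(n)\qquad(n\in\N),
\end{equation}
where $P_0,\dots,P_{r-1}\in\R(x)$ have no pole in $\N$. Throughout, we make the usual assumption $0\notin P_0(\N)$, so that the recurrence can also be run backwards.

\begin{definition}
A solution $f$ is \emph{positive} if all its terms are positive, and \emph{ultimately positive} if all but finitely many are. It is \emph{robustly ultimately positive} if every solution whose initial values are close enough to $(f(0),\dots,f(r-1))$ is ultimately positive.
\end{definition}

The \emph{Positivity Problem} and the \emph{Ultimate Positivity Problem} are to decide the first two properties, given real algebraic coefficients and initial values. Their decidability has been open; see the recent account in~\cite{Hag26}. Work on them has concentrated on two questions: which recurrences have a robustly ultimately positive solution, and for which recurrences positivity can be decided for most initial values.

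\subsection{Previous research}

\subsubsection{Existence of ultimately positive solutions}

Suppose that the $P_i$ converge and that the limiting characteristic polynomial has a unique root of maximal modulus, which is simple and nonzero. Then a robustly ultimately positive solution exists exactly when this root is positive. Order two is understood without such assumptions (see~\cite{HK25}). For order three, Hagihara~\cite{Hag26} studied the normalized recurrence
\begin{equation}\label{eq:third}
f(n+3)=f(n+2)+P(n)f(n+1)+Q(n)f(n),
\end{equation}
to which every third-order recurrence with eventually positive $P_2$ reduces. That paper gives a sufficient condition with an explicit threshold $R_P$ for $Q$. It proves necessity for $P$ roughly between $-\frac14$ and $0$, and conjectures necessity whenever $\lim P<1$.

\subsubsection{Procedures and lower bounds}

The study of positivity procedures goes back to Gerhold and Kauers~\cite{GK05} and to Kauers and Pillwein~\cite{KP10}. Ibrahim and Salvy~\cite{IS24,IS26} decide positivity for initial values outside a hyperplane when the dominant root is unique and simple. Ibrahim~\cite{Ibr25} allows several simple dominant roots under a separation condition, and Li~\cite{Li26} gives another test for a unique dominant root. Hagihara and Kawamura~\cite{HK25} treat all recurrences of order two, and Hagihara~\cite{Hag26} treats a class of order three with a multiple dominant root. Dong, Melczer and Mezzarobba~\cite{DMM22} prove positivity through asymptotic expansions with explicit errors, when the dominant singularities of the generating function are regular.

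For constant coefficients, robust variants of the problems are studied in~\cite{ABGV22}. Ouaknine and Worrell~\cite{OW14a} showed that deciding all instances of order six would have consequences in Diophantine approximation. Karimov, Nieuwveld and Ouaknine~\cite{KNO26} proved that several first-order theories involving such sequences are undecidable. We know of no earlier undecidability result for the positivity of a holonomic sequence.

\subsection{Contributions}

First, we give a decidable necessary and sufficient condition for the existence of a robustly ultimately positive solution, in every order (Theorem~\ref{thm:exist}). For~\eqref{eq:third} we make it explicit for all $P$ and $Q$ (Theorem~\ref{thm:third}). This shows exactly where Hagihara's conjecture holds (Corollary~\ref{cor:conj}).

Second, we decide positivity for all initial values outside a hypersurface, for every recurrence~\eqref{eq:rec} (Theorem~\ref{thm:proc}). This removes the restrictions on the order and the roots in~\cite{IS26,Ibr25,HK25,Hag26}.

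Third, we prove that both decision problems are undecidable, even for one fixed recurrence (Theorem~\ref{thm:undec}). The first two results combine classical tools. The third rests on a new way of coding tuples of integers into the index $n$, and its proof (Section~\ref{sec:undec}) can be read independently.

\section{Preliminaries}

\subsection{Asymptotic notation}

As in~\cite{Hag26}, for $P,Q\in\R(x)$ and $d\in\Z$ we write $P\succeq_d Q$ if $P(x)\ge Q(x)-Cx^{-d}$ for some $C$ and all large $x$. We write $P\succ_d Q$ if $Q\succeq_d P$ fails.

Let $\FF=\bigcup_{q\ge1}\CC((x^{-1/q}))$ be the field of Puiseux series at infinity. The degree of an element of $\FF[\log x]$ is the largest exponent of $x$ in it, and $\deg0=-\infty$. For formal series, the symbols $\sim$, $\asymp$, $O$, $o$ and $\lim$ refer to leading terms. Limits may be infinite. For $y\in\R$, we denote a nearest integer by $\near y$ and put $\|y\|=|y-\near y|$.

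\subsection{Monomials and formal solutions}

A \emph{monomial} is an expression
\[
\mm=\ee\cdot(\log x)^k,\qquad
\ee=\Gamma(x)^\kappa\,\lambda^x\exp\Big(\sum_\sigma s_\sigma x^\sigma\Big)x^\rho,
\]
where $k\in\N$, $\kappa\in\Q$, $\lambda\in\CC\setminus\{0\}$, $s_\sigma,\rho\in\CC$, and $\sigma$ runs over finitely many rationals in $(0,1)$. We call it \emph{positive} if $\lambda>0$ and all $s_\sigma$ and $\rho$ are real. Its \emph{ratio} is the convergent Puiseux series
\begin{equation}\label{eq:ratio}
\frac{\ee(x+1)}{\ee(x)}=\lambda x^\kappa\exp\Big(\sum_\sigma\sigma s_\sigma x^{\sigma-1}+\frac\rho x+o(1/x)\Big).
\end{equation}
For two monomials, either $|\mm|=|\mm'|$ identically, or one modulus is $O(1/\log x)$ times the other. Which case occurs is found by comparing lexicographically $\kappa$, $|\lambda|$, the numbers $\re s_\sigma$ for decreasing $\sigma$, $\re\rho$, and $k$.

A \emph{formal solution} is an expression $\ee a$, with $0\ne a\in\FF[\log x]$, that satisfies~\eqref{eq:rec} formally. Rational powers of $x$ may be moved between $\ee$ and $a$. We use the classical formal theory in the following form.

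\begin{theorem}[{\cite{Bir30}; see \cite[Chapter~6]{PS97} and \cite[Section~2.4]{Kau23}}]\label{thm:formal}
The formal solutions of~\eqref{eq:rec} span a complex vector space of dimension $r$. If formal solutions $\hat y_1,\dots,\hat y_r$ form a basis, their Casoratian $\det(\hat y_j(x+i))_{0\le i<r,\,1\le j\le r}$ is nonzero. If the $P_i$ have algebraic coefficients, there is such a basis with algebraic parameters and coefficients, and any number of its terms can be computed.
\end{theorem}

The leading term of a formal solution is a constant times a monomial. We call these the \emph{monomials of the recurrence}. There are exactly $r$ of them (Lemma~\ref{lem:basis}), and those of largest modulus are \emph{dominant}.

\subsection{Other tools}

We use quantifier elimination over the reals, and the fact that the lattice of multiplicative relations among given algebraic numbers is computable (\cite{Mas88}; see~\cite{OW14b}).

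We also use the closure properties in~\cite{Sta80,Kau23}, which hold over $\Q$. Holonomic sequences are closed under sums, termwise products and restriction to arithmetic progressions, and finitely many of them satisfy a common recurrence. A power series has holonomic coefficients if and only if it is D-finite, and D-finite series form a ring. In these statements a recurrence is only required to hold for large $n$.

Finally, by the Davis--Putnam--Robinson--Matiyasevich theorem~\cite{Mat93}, for every recursively enumerable $K\subseteq\N$ there is $U\in\Z[Y_0,\dots,Y_m]$ such that, for $p\in\N$,
\begin{equation}\label{eq:dprm}
p\in K\iff U(p,k_1,\dots,k_m)=0\ \text{ for some }k_1,\dots,k_m\in\Z.
\end{equation}

\section{Results}

\subsection{Robustly ultimately positive solutions}

\begin{theorem}\label{thm:exist}
The recurrence~\eqref{eq:rec} has a robustly ultimately positive solution if and only if one of its dominant monomials is positive. It has an ultimately positive solution if and only if one of its monomials is positive. Both conditions are decidable for real algebraic coefficients.
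\end{theorem}

For~\eqref{eq:third}, the first condition can be written out. When $P$ is bounded at infinity, write $P=p_0+p_1/x+p_2/x^2+\cdots$.

\begin{theorem}\label{thm:third}
Let $0\notin Q(\N)$. If $\lim P\ne-\infty$, the recurrence~\eqref{eq:third} has a robustly ultimately positive solution if and only if $Q\succeq_d R_P$, where $R_P$ and $d$ are as follows.
\begin{enumerate}[(I)]
\item If $P\succ_2 1+\frac2x$, then $R_P=-P(x-1)$. Here $d=3$ if $\lim P=1$, and $d=2-\lceil\frac32\deg P\rceil$ otherwise.
\item If $-\frac13-\frac1{9x^2}\preceq_3P\preceq_2 1+\frac2x$, put $a=\frac13(1+\sqrt{1+3p_0})$.
\begin{itemize}
\item If $p_0>-\frac13$, then $d=3$ and
\[
R_P=a^3-a^2-p_0a-\frac{p_1a}x-\Big(p_2a+\frac{(a+p_0+p_1)^2}{4(3a-1)}\Big)\frac1{x^2}.
\]
\item If $p_0=-\frac13$ and $p_1>0$, then $d=2$ and $R_P=\frac1{27}-\frac{p_1}{3x}$.
\item If $p_0=-\frac13$ and $p_1=0$, then $d=4$ and
\[
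R_P=\frac1{27}-\frac{p_2}{3x^2}-\Big(\frac{p_2+p_3}3+\frac{2(1+9p_2)^{3/2}}{81\sqrt3}\Big)\frac1{x^3}.
\]
\end{itemize}
\item If $P\prec_3-\frac13-\frac1{9x^2}$, then $R_P=-P(x-\frac12)^3$ and $d=2-\deg(P+\frac13)$.
\end{enumerate}
If $\lim P=-\infty$, such a solution exists if and only if $\lim Q=+\infty$ and either $2\deg Q>3\deg P+3$, or $\deg P=1$, $\deg Q=3$ and $\lim Q/P^3\le-1$.
\end{theorem}

The formulas in (II) are Hagihara's, and their sufficiency for $P\prec_2 1-\frac2x$ is proved in~\cite{Hag26}. The conjecture of that paper states that, if $\lim P<1$, a robustly ultimately positive solution exists only when $P$ is in the range of (II) and $Q\succeq_dR_P$. Theorem~\ref{thm:third} gives the following at once.

\begin{corollary}\label{cor:conj}
Let $\lim P<1$. If $P\succeq_3-\frac13-\frac1{9x^2}$, Hagihara's conjecture holds for all $Q$. For every other $P$, it fails for $Q=(x+1)^m$ with $m$ large.
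\end{corollary}

A small counterexample is $(P,Q)=(-1,6)$, whose characteristic polynomial is $(z-2)(z^2+z+3)$.

\subsection{A procedure for all recurrences}

\begin{theorem}\label{thm:proc}
To each recurrence~\eqref{eq:rec} one can associate a set $H\subseteq\R^r$, contained in the zero set of a nonzero real polynomial, so that the following hold.
\begin{enumerate}[(1)]
\item There is a procedure that takes any recurrence and initial values with real algebraic data and decides positivity. It halts if and only if $(f(0),\dots,f(r-1))\notin H$ or $f$ is not positive.
\item There is such a procedure for ultimate positivity that halts if and only if $(f(0),\dots,f(r-1))\notin H$.
\item If a robustly ultimately positive solution exists, $H$ is the boundary of the set of initial values of ultimately positive solutions. If none exists, or if the dominant monomial is unique, $H$ lies in a hyperplane.
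\end{enumerate}
\end{theorem}

Thus the first procedure proves the positivity of every positive solution that is robustly ultimately positive. The certificates of~\cite{Hag26} are strict inequalities in finitely many terms, so they accept only such solutions. Under the hypothesis of~\cite{IS26} the dominant monomial is unique, by Lemma~\ref{lem:roots}(1), and we recover an exceptional hyperplane.

\subsection{Undecidability}

\begin{theorem}\label{thm:undec}
Let $K\subseteq\N$ be recursively enumerable. There are a recurrence~\eqref{eq:rec} with $P_0,\dots,P_{r-1}\in\Z[x]$ and $0\notin P_0(\N)$, and integer solutions $f_0,f_1,f_2$, such that for every $p\in\N$ the solution $f_0+pf_1+p^2f_2$
\begin{itemize}
\item is positive if $p\notin K$, and
\item has infinitely many negative terms if $p\in K$.
\end{itemize}
In particular, the Positivity Problem and the Ultimate Positivity Problem are undecidable, even for one fixed recurrence.
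\end{theorem}

The same reduction applies if positivity is defined by $f(n)\ge0$. Since non-positivity is semi-decidable, the Positivity Problem is $\Pi^0_1$-complete.

\section{Method}

For Theorems~\ref{thm:exist} and~\ref{thm:proc}, we lift the formal solutions to actual ones. That this is possible is the theorem of Birkhoff and Trjitzinsky~\cite{BT33}. We need computable error bounds, so we give a proof, using the discrete Levinson method of Benzaid and Lutz~\cite{BL87}. The sign of a solution is then governed by a linear form on a compact group of phases. This step adapts the treatment of constant coefficients in~\cite{OW14b,ABGV22}. Logarithmic averages take the place of Kronecker's theorem, because phases such as $n^i$ occur. For Theorem~\ref{thm:third}, we find the monomials through indicial polynomials, as in the theory of generalized exponents~\cite{CHL10}.

Theorem~\ref{thm:undec} is a reduction from Hilbert's tenth problem. The idea of coding several unknowns into one variable through oscillating functions is due to Richardson~\cite{Ric68}. Laczkovich~\cite{Lac03} does this with $x$, $\sin x^d$ and $\sin(x\sin x^d)$, and Adamczewski and Konieczny~\cite{AK23} use nested integer parts. Such nesting is not available for holonomic sequences. What they can imitate, up to a positive factor, are polynomials in $t$, $\cos t^d$ and $\sin t^d$, where $t=n^{1/D}$. These give access to the integers $\near{\omega t^d}$, where $\omega=1/(2\pi)$, but only when $\|\omega t^d\|$ is small.

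We therefore need an integer polynomial in these integers that can take any prescribed value. If $\omega$ were $1$, then $\near{t^2}-\near t^2$ would do. For $\omega=1/(2\pi)$, a product of two accessible integers carries one factor $\omega$ too many. For $a\approx\omega t^{11}$ and $b\approx\omega t^{19}$, the quotient $b^{112}/a^{111}\approx\omega t^{907}$ has the right power of $\omega$, but it is not an integer. We remove the division in two steps. From rounding errors we build an integer that roughly equals $b^2/a^3$. A truncated binomial series then turns this rough value into a very accurate polynomial approximation of the quotient.

\section{Proof}

\subsection{Proof of Theorems~\ref{thm:exist} and~\ref{thm:proc}}

\subsubsection{Reduction to two lemmas}

The \emph{logarithmic mean} of a sequence $g$ is $\lim_{X\to\infty}(\log X)^{-1}\sum_{2\le n\le X}g(n)/n$.

\begin{lemma}\label{lem:torus}
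Every monomial $\zeta\ne1$ of modulus one has logarithmic mean $0$. For a tuple $\zeta=(\zeta_j)_{j\in J}$ of monomials of modulus one, let
\[
\TT=\{z\in\CC^J: |z_j|=1\text{ for all }j,\text{ and }z^l=1\text{ for all }l\in\Z^J\text{ with }\zeta^l=1\}.
\]
Then $\zeta(n)\in\TT$ for all $n\ge1$, and every point of $\TT$ is a limit point of this sequence.
\end{lemma}

\begin{lemma}\label{lem:basis}
The recurrence~\eqref{eq:rec} has exactly $r$ monomials $\mm_1,\dots,\mm_r$, and a basis of complex solutions with
\[
y_j(n)=\mm_j(n)\big(1+O(1/\log n)\big).
\]
For algebraic coefficients, one can compute the $\mm_j$, a constant and a starting index for the $O$-estimate, and arbitrarily good approximations of the initial values of the $y_j$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $J$ index the dominant monomials, let $M$ be their common modulus, and put $\zeta_j=\mm_j/M$. For a real solution $f=\sum_jc_jy_j$ we have
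\begin{equation}\label{eq:main}
\frac{f(n)}{M(n)}=\ell_f(\zeta(n))+O(1/\log n),\qquad \ell_f(z)=\sum_{j\in J}c_jz_j.
\end{equation}
By Lemma~\ref{lem:torus}, $\ell_f$ is real on $\TT$, and
\[
\mu(f):=\min_\TT\ell_f=\liminf_{n\to\infty}f(n)/M(n).
\]
The function $\mu$ is continuous, so $\mu(f)>0$ implies that $f$ is robustly ultimately positive. Conversely, let $f$ be robustly ultimately positive and let $j\in J$. For a small $\varepsilon>0$, the four solutions $f\pm\varepsilon\re y_j$ and $f\pm\varepsilon\operatorname{Im}y_j$ are ultimately positive. Hence $f\ge\varepsilon|y_j|/2$ eventually, and $\mu(f)>0$.

If a dominant $\mm_j$ is positive, then $\mu(\re y_j)=1$. If none is, the coordinates $z_j$ are distinct nontrivial characters of the compact group $\TT$. Then $\ell_f$ has Haar mean zero, and it vanishes on $\TT$ only if $c_j=0$ for all $j\in J$. Thus $\mu(f)\le0$, with equality only in that case. This proves the first statement.

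If any $\mm_j$ is positive, $\re y_j$ is ultimately positive. If none is and $f\ne0$, repeat the last argument with $J$ indexing the largest monomials among those with $c_j\ne0$. It shows that $f$ is negative infinitely often. Decidability follows from Lemma~\ref{lem:basis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proc}]
Identify solutions with their initial values and let $H=\{f:\mu(f)=0\}$. This set is semialgebraic, since the $c_j$ are linear in $f$ and $\TT$ is real algebraic.

If the dominant monomial is unique, or no dominant monomial is positive, then $H=\{f:c_j=0\text{ for }j\in J\}$, a proper subspace. If a dominant $\mm_j$ is positive, then $\mu(f+\tau\re y_j)=\mu(f)+\tau$ for $\tau\in\R$. So $H$ has empty interior and is the boundary described in (3). A semialgebraic set with empty interior lies in the zero set of a nonzero polynomial.

Now let the data be algebraic. The relation $\zeta^l=1$ consists of a multiplicative relation among the algebraic numbers $\lambda_j/|\lambda_j|$ and linear equations in $l$ with algebraic coefficients. Hence equations for $\TT$ are computable. The $c_j$ can be approximated by Lemma~\ref{lem:basis}. For Gaussian rationals $\tilde c_j$, the minimum of $\re\sum\tilde c_jz_j$ on $\TT$ is computable by quantifier elimination, and it is within $\sum|c_j-\tilde c_j|$ of $\mu(f)$. So $\mu(f)$ can be approximated to any precision.

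For (2), refine the approximation until the sign of $\mu(f)$ is known. For (1), search for a non-positive term, and in parallel for a rational $\mu_0$ with $0<\mu_0<\mu(f)$. If $\mu_0$ is found, compute $C$ and $N$ such that the error in~\eqref{eq:main} is at most $C/\log n$ for $n\ge N$. Since $\zeta(n)\in\TT$, we have $f(n)>0$ for $n\ge\max\{N,e^{C/\mu_0}\}$. The remaining terms are checked directly. This procedure fails to halt exactly when $f$ is positive and $\mu(f)=0$.
\end{proof}

\subsubsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:torus}]
Write $\zeta=\gamma^xe^{i\psi(x)}$, where $|\gamma|=1$ and $\psi$ is a real linear combination of $\log x$ and powers $x^\sigma$ with $0<\sigma<1$. The derivative of $e^{i\psi(x)}/x$ is absolutely integrable at infinity. If $\gamma\ne1$, summation by parts shows that $\sum_{n\le X}\zeta(n)/n$ is bounded. If $\gamma=1$, this sum is $\int_1^Xe^{i\psi(x)}\,dx/x+O(1)$. As $\psi\ne0$, the function $1/(x\psi'(x))$ is eventually monotone and bounded, so the integral is bounded by integration by parts.

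For a tuple, it follows that the logarithmic mean of $\zeta(n)^l$ equals the Haar mean of $z^l$ on $\TT$, for every $l$. By uniform approximation, the two means agree for all continuous functions on $\TT$. Hence every nonempty open subset of $\TT$ is visited infinitely often.
\end{proof}

For $u\in\FF$, write $u^{[i]}=u(x)u(x+1)\cdots u(x+i-1)$.

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
\emph{Distinct leading terms.} Take a basis $\hat y_j=\ee_ja_j$, normalized so that $a_j$ has leading term $(\log x)^{k_j}$. Let $u_j$ be the ratio of $\ee_j$, and let $q$ be a common denominator of the exponents in all $a_j$ and $u_j$. The Casoratian is $\ee_1\cdots\ee_r\det\hat T$, where $\hat T=(u_j^{[i]}a_j(x+i))_{i,j}$.

While two basis elements have the same leading monomial, replace one by their difference and normalize again. This either lowers its $k_j$, or lowers its exponent $\rho_j$ by at least $1/q$. The Casoratian changes only by a constant factor, so in the second case $\deg\det\hat T$ rises by at least $1/q$. This degree is bounded above in terms of the $\kappa_j$, so the process stops. The leading monomials $\mm_j$ are now distinct, and the leading monomial of any formal solution is one of them.

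\emph{Actual solutions.} Let $A$ be the companion matrix of~\eqref{eq:rec} and $\Lambda=\operatorname{diag}(u_1,\dots,u_r)$. Then $A(x)\hat T(x)=\hat T(x+1)\Lambda(x)$. Delete from each $a_j$ the terms of degree below $-L$, obtaining $\tilde a_j$, and let $T$ be the corresponding matrix. For large $L$, the determinants of $T$ and $\hat T$ have the same leading term. Thus $T^{-1}=O(x^C)$ and $A(x)T(x)-T(x+1)\Lambda(x)=O(x^{C-L})$, with $C$ independent of $L$.

Fix $j$ and substitute $(y(n),\dots,y(n+r-1))^\top=\ee_j(n)T(n)w(n)$. For large $L$ and $N\ge5$, the recurrence becomes
\begin{equation}\label{eq:levinson}
w(n+1)=\big(\Lambda(n)/u_j(n)+R(n)\big)w(n),\qquad |R(n)|\le n^{-3}\quad(n\ge N),
\end{equation}
in the maximum norm. Put $g_i=\ee_i/\ee_j$. By~\eqref{eq:ratio}, we can choose $\delta\in(0,1]$ and enlarge $N$ so that, for each $i$, either $|g_i(n)|$ is non-decreasing or $n^\delta|g_i(n)|$ is non-increasing for $n\ge N$. In these two cases, respectively, impose
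\[
w_i(n)=[i=j]-\sum_{k\ge n}\frac{g_i(n)}{g_i(k+1)}\big(R(k)w(k)\big)_i,\qquad
w_i(n)=\sum_{N\le k<n}\frac{g_i(n)}{g_i(k+1)}\big(R(k)w(k)\big)_i.
\]
Here $[i=j]$ is $1$ if $i=j$ and $0$ otherwise. These equations imply~\eqref{eq:levinson}. Each sum has modulus at most
\[
n^{-\delta}\sum_{k\ge N}(k+1)k^{-3}\,\sup|w|\le\tfrac12n^{-\delta}\sup|w|.
\]
So the right-hand sides define a contraction on bounded sequences. Its fixed point satisfies $\sup|w|\le2$ and $|w_i(n)-[i=j]|\le n^{-\delta}$. Therefore $y_j=\ee_j\sum_i\tilde a_iw_i$ has the required asymptotics. It extends backwards to $\N$ because $0\notin P_0(\N)$.

Suppose that $\sum c_jy_j=0$ nontrivially, and let $\mm_i$ have maximal modulus subject to $c_i\ne0$. Dividing by $\mm_i$ and taking logarithmic means gives $c_i=0$ by Lemma~\ref{lem:torus}. Hence the $y_j$ form a basis.

\emph{Effectivity.} The elimination and the choice of $L$ need only leading terms of series known to be nonzero. The entries of $T$, $\Lambda$ and $A(x)T(x)-T(x+1)\Lambda(x)$ are polynomials in $\log x$. Their coefficients are explicit elementary functions of $x^{-1/q}$, meromorphic at $0$, with computable algebraic Laurent coefficients. Cauchy's estimates give computable bounds on their remainders, and hence give $N$ and all constants. Finally, $w(N)$ is approximated by iterating the contraction and truncating the sums, whose tails are bounded explicitly.
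\end{proof}

\subsection{Proof of Theorem~\ref{thm:third}}

\subsubsection{Finding the monomials}

By~\eqref{eq:ratio}, each nonzero $u\in\FF$ agrees, up to a factor $1+o(1/x)$, with the ratio of a unique monomial $\ee_u$ without logarithm. This monomial is positive if and only if $\arg u=o(1/x)$. Moreover,
\begin{equation}\label{eq:compare}
\ee_vx^{s'}=O(|\ee_ux^s|)\iff\lim x\log|u/v|\ge\re(s'-s).
\end{equation}
Let $\chi(z)=z^r-\sum_{i<r}P_i(x)z^i=\sum_i\chi_iz^i$. Its roots are taken in $\FF$, and $\chi'$ denotes the derivative in $z$. Given $u$, put
\[
b_k=\sum_i\binom ik\chi_iu^{[i]},\quad \nu=\max_k(\deg b_k-k),\quad
I_u(s)=\sum_k\big(\lim x^{-\nu-k}b_k\big)\,s(s-1)\cdots(s-k+1).
\]

\begin{lemma}\label{lem:indicial}
The expression $\ee_ux^s(\log x)^k$ is a monomial of the recurrence if and only if $s$ is a root of $I_u$ of multiplicity greater than $k$.
\end{lemma}

\begin{proof}
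The forward difference $\Delta$ maps the series that are $o(1)$ onto those that are $o(1/x)$. Taking exponentials, we find $\hat e\in\ee_u\FF$ with $\hat e\sim\ee_u$ and $\hat e(x+1)=u\hat e(x)$. Then $\hat ey$ solves the recurrence if and only if $\sum b_k\Delta^ky=0$. For a polynomial $g$, this operator maps $x^sg(\log x)$ to $x^{s+\nu}(I_u(s+\partial)g)(\log x)$ plus terms with lower powers of $x$, where $\partial$ is differentiation. The equation $I_u(s+\partial)g=0$ says that $\deg g$ is less than the multiplicity of $s$. This proves necessity. Every operator $I_u(s'+\partial)$ is surjective on polynomials, so the lower terms can be cancelled one after another. The degree in $\log x$ rises only at the finitely many roots of $I_u$. This proves sufficiency.
\end{proof}

\begin{lemma}\label{lem:roots}
\begin{enumerate}[(1)]
\item The ratio of each monomial of the recurrence is asymptotic to a root of $\chi$. Let $z$ be a simple root to which no other root is asymptotic. Then exactly one monomial has ratio asymptotic to $z$, namely $\ee_zx^s$ with
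\[
s=-\deg z\cdot\lim\frac{z\chi''(z)}{2\chi'(z)}.
\]
\item Consider~\eqref{eq:third} with $P,Q$ bounded, and let $a\ne0$ be a root of $\lim\chi$ of multiplicity $m\in\{2,3\}$. Let $z$ be a root of $\chi$ with $z-a\asymp x^{-\sigma}$ and $\chi'(z)\asymp x^{-(m-1)\sigma}$, where $0<\sigma<1$. Then $\ee_zx^s$ is a monomial of the recurrence for
\[
s=-\lim\frac{x(3z-1)}{\chi'(z)}\frac{dz}{dx}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=\max_i\deg(\chi_iu^i)$. By Gauss's lemma, $h=\sum_w\max\{\deg u,\deg w\}$, summed over the roots $w$. We have $u^{[i]}=u^i(1+\binom i2\frac{\deg u}x+o(1/x))$. Hence $b_k=O(x^h)$ for all $k$, and
\[
b_0=\chi(u)+\frac{\deg u}{2x}u^2\chi''(u)+o(x^{h-1}),\qquad b_1=u\chi'(u)+o(x^h).
\]
So $I_u$ can have a root only if $\prod_w(u-w)=\chi(u)=O(x^{h-1})$. This forces $u\sim z$ for some root $z$. If $z$ is as in the statement, it forces $u=z(1+O(1/x))$, so that $\ee_u$ is $\ee_z$ times a power of $x$. For $u=z$ we have $b_1\asymp x^h$. Thus $I_z$ is linear, with root $-\lim xb_0/b_1$.

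(2) For $u=z$, Taylor expansion gives
\[
b_0=z(3z-1)\frac{dz}{dx}+O(x^{-\sigma-2}),\qquad b_1=z\chi'(z)+O(x^{-\sigma-1}).
\]
Also $3z-1$ and $b_2$ are $O(x^{-(m-2)\sigma})$, and $b_3=O(1)$. Hence $\nu=\deg b_1-1=-(m-1)\sigma-1$, and $b_2,b_3$ do not contribute to $I_z$. Again $I_z$ is linear with root $-\lim xb_0/b_1$.
\end{proof}

\subsubsection{The case analysis}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
Call the recurrence \emph{good} if a dominant monomial is positive. By Theorem~\ref{thm:exist}, we must show that the stated conditions characterize goodness. If $1<\lim P\le\infty$, then $P(x)-P(x-1)=O(x^{-d})$ for the $d$ in (I), and condition (I) is equivalent to
\begin{equation}\label{eq:largeP}
\lim x(P+Q)P^{-3/2}\ge0.
\end{equation}

\emph{The limit polynomial.} Let $\kappa=\max\{0,\frac12\deg P,\frac13\deg Q\}$. Then $x^{-3\kappa}\chi(x^\kappa z)$ tends to a polynomial $z^3-\varepsilon z^2-pz-q\ne z^3$, where $\varepsilon=1$ if $\kappa=0$ and $\varepsilon=0$ otherwise. Its roots have sum $\varepsilon\ge0$, so a root of maximal modulus is positive or simple. By Lemma~\ref{lem:roots}(1), the recurrence is not good if no root of maximal modulus is positive. It is good if a simple positive root exceeds the other roots in modulus.

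A root $\lambda>0$ has cofactor $g(z)=z^2+(\lambda-\varepsilon)z+\lambda^2-\varepsilon\lambda-p$. The roots of $g$ lie in $|z|\le\lambda$ if and only if $g(0)\le\lambda^2$ and $g(\pm\lambda)\ge0$, that is,
\begin{equation}\label{eq:schur}
-\varepsilon\lambda\le p\le\min\{3\lambda^2-2\varepsilon\lambda,\ \lambda^2\}.
\end{equation}
They lie in $|z|<\lambda$ if and only if both inequalities are strict.

If $\kappa>0$, then~\eqref{eq:schur} says that $p,q\ge0$. So the recurrence is good if $p,q>0$, and not good if $p<0$ or $q<0$. This agrees with the theorem.

If $\kappa=0$, write $Q=q_0+q_1/x+\cdots$. Now~\eqref{eq:schur} says that $\lambda\ge\lambda^*$, and is strict for $\lambda>\lambda^*$. Here $\lambda^*$ is $-p_0$, $a$ or $\sqrt{p_0}$, according as $p_0\le-\frac13$, $-\frac13\le p_0\le1$ or $p_0\ge1$, with $a$ as in (II). The function $\lambda^3-\lambda^2-p_0\lambda$ increases on $[\lambda^*,\infty)$, and its value at $\lambda^*$ is $\lim R_P$. So the recurrence is good if $q_0>\lim R_P$, and not good if $q_0<\lim R_P$. From now on, when $\kappa=0$ we assume $q_0=\lim R_P$. Four cases remain.

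\medskip\emph{Case 1: $\kappa=0$ and $p_0>1$, or $\kappa>0$ and $p>0=q$.}
There are real roots $z_\pm\sim\pm\sqrt P$ and a smaller root $z_0$. Lemma~\ref{lem:roots}(1) gives the same $s$ for $z_+$ and $z_-$. From $-(P+Q)=\chi(1)=(1-z_0)(1-z_+)(1-z_-)$ we get
\[
z_++z_-=1-z_0=\frac{P+Q}{P-1}(1+o(1)).
\]
By~\eqref{eq:compare}, goodness means $\lim x(z_++z_-)/\sqrt P\ge0$, which is~\eqref{eq:largeP}.

\medskip\emph{Case 2: $\kappa=0$ and $p_0<-\frac13$, or $\kappa>0$ and $p=0<q$.}
The limit polynomial has a positive root and two non-real roots of the same modulus. Let $z,w,\bar w$ be the corresponding roots of $\chi$. Lemma~\ref{lem:roots}(1) gives $s=-\kappa$ for all three. Vieta's formulas give
\begin{equation}\label{eq:vieta}
z^2-|w|^2=z+P.
\end{equation}
So goodness means $\lim x(z+P)/z^2\ge0$.

If $\kappa=0$, evaluating $\chi(-P)$ gives $z+P=(Q+P^3)/|P+w|^2$. The condition is therefore $Q\succeq_2-P^3$, which is (III).

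If $\kappa>0$, then $z\sim Q^{1/3}$, and the condition holds whenever $\lim P\ne-\infty$. Let $\lim P=-\infty$ and $k=\deg P$. If $\kappa>\frac{k+1}2$, then $xP/z^2\to0$ and the condition holds. If $\kappa\le\frac{k+1}2$ and $\kappa<k$, it fails. The only other possibility is $\kappa=k=1$, where it says that $\lim Q/P^3\le-1$.

\medskip\emph{Case 3: $\kappa=0$ and $-\frac13<p_0\le1$.}
The limit polynomial has the double root $a$ and the simple root $1-2a$. We have $|1-2a|<a$ unless $a=1$. Expand
\[
\chi(a+y)=\chi(a)+(p_0-P)y+(3a-1)y^2+y^3,\qquad \chi(a)=-\frac{\eta_1}x-\frac{\eta_2}{x^2}+O(x^{-3}),
\]
where $\eta_i=q_i+ap_i$. If $\eta_1\ne0$, two roots satisfy $y^2\sim\eta_1/((3a-1)x)$, and Lemma~\ref{lem:roots}(2) applies to them. For $\eta_1>0$, the root with $y>0$ gives a positive dominant monomial. For $\eta_1<0$, neither monomial is positive, and the third is not dominant (if $a<1$) or not positive (if $a=1$). This agrees with the theorem.

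If $\eta_1=0$, then
\[
I_a(s)=a^2(3a-1)s(s-1)-ap_1s-\eta_2.
\]
Since $a(3a-1)=a+p_0$, its roots are real if and only if $\eta_2\ge-(a+p_0+p_1)^2/(4(3a-1))$. For $a<1$, this is equivalent to goodness by Lemma~\ref{lem:indicial}, and it is (II).

For $a=1$, the third root of $\chi$ is $-1-p_1/(2x)+O(x^{-2})$, with monomial $(-1)^xx^{p_1/2}$. So goodness means that $I_1$ has a real root $s\ge p_1/2$. The vertex of $I_1$ is at $(2+p_1)/4$. For $p_1\le2$, it is thus enough that the roots be real, which is (II). For $p_1>2$, the condition is $I_1(p_1/2)=-p_1-\eta_2\le0$. This is $Q\succeq_3-P(x-1)$, as in (I).

\medskip\emph{Case 4: $\kappa=0$ and $p_0=-\frac13$.}
Here $\chi(\frac13+y)=y^3-Ay-B$, where $A=P+\frac13$ and $B=Q+\frac P3+\frac2{27}=\sum_{i\ge1}B_ix^{-i}$. Substituting $R_P$ from (II) or (III), we see that $Q\succeq_dR_P$ reads
\begin{equation}\label{eq:triple}
\begin{aligned}
B&\succeq_20&&\text{if }p_1>0,\\
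B&\succeq_3\big(p_1^2-\tfrac{p_1}6\big)x^{-2}&&\text{if }p_1<0,\\
B&\succeq_4-\big(\tfrac{p_2}3+\tfrac2{81\sqrt3}\max\{0,1+9p_2\}^{3/2}\big)x^{-3}&&\text{if }p_1=0.
\end{aligned}
\end{equation}

Suppose that $B_1\ne0$, or that $B_1=p_1=0\ne B_2$. Then the three roots $y$ are asymptotic to the cube roots of $B$. Lemma~\ref{lem:roots}(2) applies to all of them, and the dominant monomials come from those with the largest real part. So the recurrence is good if and only if $B$ is eventually positive, in agreement with~\eqref{eq:triple}.

Suppose that $B_1=0\ne p_1$. Two roots $w=\frac13+y$ satisfy $y^2\sim p_1/x$, and Lemma~\ref{lem:roots}(2) gives the monomials $\ee_wx^{3/4}$. As $I_{1/3}(s)=-B_2-p_1s/3$, the third monomial is $3^{-x}x^{-3B_2/p_1}$. This is $\ee_z$ for the third root $z=\frac13-B_2/(p_1x)+O(x^{-2})$. If $p_1>0$, all three monomials are positive. If $p_1<0$, only $\ee_z$ is. By~\eqref{eq:compare} and~\eqref{eq:vieta}, it is dominant if and only if
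\[
\lim x\log|z/w|=\tfrac92(p_1-B_2/p_1)\ge\tfrac34.
\]
This is $B_2\ge p_1^2-p_1/6$, as in~\eqref{eq:triple}.

Finally, suppose that $B_1=B_2=p_1=0$. All three monomials come from
\[
27I_{1/3}(1+v)=v^3-(1+9p_2)v-(9p_2+27B_3).
\]
The recurrence is good if and only if this cubic has a real root of maximal real part. As the roots have sum zero, this means that it has a root $v\ge0$. Equivalently,
\[
9p_2+27B_3\ge\min_{v\ge0}\big(v^3-(1+9p_2)v\big)=-2\big(\max\{0,1+9p_2\}/3\big)^{3/2},
\]
which is the last line of~\eqref{eq:triple}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:undec}}\label{sec:undec}

Put $\omega=1/(2\pi)$. Let $\mathcal R$ be the ring of functions of $t$ generated over $\Q$ by $\omega$, $t$, and $\cos t^d$ and $\sin t^d$ for all integers $d\ge1$. We derive the theorem from a coding lemma and an approximation lemma, which are proved afterwards.

\subsubsection{The reduction}

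\begin{lemma}\label{lem:code}
For every $m\in\N$, there are a finite set $E$ of positive integers, polynomials $G_0,\dots,G_m\in\Z[X_d:d\in E]$ and an integer $D_0$ with the following property. For all $D\ge D_0$ and $k_0,\dots,k_m\in\Z$, there is an infinite set of $n\in\N$ along which $t=n^{1/D}$ satisfies
\[
\|\omega t^d\|=O(1/t)\quad(d\in E),\qquad G_j\big((\near{\omega t^d})_{d\in E}\big)=k_j\quad(0\le j\le m).
\]
\end{lemma}

\begin{lemma}\label{lem:transfer}
Let $\Phi\in\mathcal R$. For every sufficiently large integer $h$ and every prime $D\ge8h$, there is a rational sequence $f$, holonomic over $\Q$, such that
\[
f(n)=\exp(t^h)\big(\Phi(t)+O(n^{-1/4})\big),\qquad t=n^{1/D}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:undec}]
Take $U$ as in~\eqref{eq:dprm}, and take $E,G_0,\dots,G_m,D_0$ from Lemma~\ref{lem:code}. Let $V=U(G_0,\dots,G_m)$. Let $S$ be the Taylor polynomial of $\arcsin$ of order $2M$, where $M$ is chosen below. Define elements of $\mathcal R$ by
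\[
\Pi(t)=t\sum_{d\in E}(1-\cos t^d),\qquad \xi_d(t)=\omega\big(t^d-S(\sin t^d)\big).
\]
If $t$ is large and $\Pi(t)\le1$, then $t^d-2\pi\near{\omega t^d}$ is $O(t^{-1/2})$ and equals $\arcsin(\sin t^d)$. Hence $\xi_d(t)=\near{\omega t^d}+O(t^{-M})$. Put $g=G_0(\xi)$ and $v=V(\xi)$, and fix $M>\max E\cdot\max\{\deg G_0,\deg V\}$. Then, as $t\to\infty$ subject to $\Pi(t)\le1$,
\begin{equation}\label{eq:read}
g(t)=G_0\big((\near{\omega t^d})_d\big)+o(1),\qquad v(t)=V\big((\near{\omega t^d})_d\big)+o(1).
\end{equation}
For $p\in\N$, let
\begin{equation}\label{eq:Phi}
\Phi_p=(g-p)^2+v^2+\Pi-\tfrac12.
\end{equation}
Choose $t_0\ge2$ and $C>0$ so that, for $t\ge t_0$, both errors in~\eqref{eq:read} are at most $\frac1{10}$ when $\Pi(t)\le1$, and $|g(t)|\le t^C$ always. Neither constant depends on $p$.

Suppose that $p\notin K$ and $t\ge t_0$. If $\Pi(t)>1$, then $\Phi_p(t)>\frac12$. Otherwise, $g(t)-p$ and $v(t)$ are within $\frac1{10}$ of two integers, which by~\eqref{eq:dprm} are not both zero. In both cases,
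\begin{equation}\label{eq:sound}
\Phi_p(t)\ge\tfrac14.
\end{equation}
Suppose instead that $p\in K$. Apply Lemma~\ref{lem:code} to a zero $(p,k_1,\dots,k_m)$ of $U$. Along the resulting $n$ we have $\Pi(t)=O(1/t)$, and so by~\eqref{eq:read},
\begin{equation}\label{eq:complete}
\Phi_p(n^{1/D})\to-\tfrac12.
\end{equation}

Now apply Lemma~\ref{lem:transfer} to the three coefficients of $\Phi_p$ as a polynomial in $p$. Use a common $h$ and a common prime $D>\max\{D_0,8h,8C\}$. We obtain $f_0,f_1,f_2$ such that, uniformly in $p$,
\[
(f_0+pf_1+p^2f_2)(n)=\exp(t^h)\big(\Phi_p(t)+O((1+p^2)n^{-1/4})\big).
\]
For $p\in K$, this is negative infinitely often by~\eqref{eq:complete}. For $p\notin K$ and $t\ge t_0$, we have
\[
p^2\le2(g-p)^2+2g^2\le2\Phi_p+1+2t^{2C}.
\]
With~\eqref{eq:sound}, this gives $1+p^2=O(t^{2C}\Phi_p(t))$, uniformly in $p$. As $t^{2C}n^{-1/4}\to0$, there is a single $N$ such that $(f_0+pf_1+p^2f_2)(n)>0$ for all $n\ge N$ and all $p\notin K$.

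For large $n$, the three sequences satisfy a common recurrence~\eqref{eq:rec} over $\Q(x)$ with $P_0\ne0$. Let $R\in\Z[x]$ be the square of a common denominator of its coefficients. Enlarge $N$ so that the recurrence holds and $R$, $P_0$ have no zero from $N$ on. Multiplying the sequences by $\prod_{k=N}^{n-r}R(k)>0$ replaces $P_i(x)$ by $P_i(x)R(x)\cdots R(x-r+i+1)\in\Z[x]$. Finally, shift the index by $N+r$ and clear the denominators of the $3r$ initial values. Undecidability follows by taking $K$ to be the halting set.
\end{proof}

\subsubsection{Coding integers into the index}

We first code one integer. Let $E_0=\{2,4,6,11,19,907\}$, and define polynomials with integer coefficients by
\[
W=X_4^2-X_2X_6,\qquad
F=W^{37}\sum_{i=0}^{19}\binom{36+i}{i}\big(X_{19}^2-X_{11}^3W\big)^iX_{19}^{38-2i},\qquad
G=X_{907}-F.
\]
Put $Z=X_{11}^3W/X_{19}^2$. Then $F=W^{37}X_{19}^{38}\sum_{i\le19}\binom{36+i}i(1-Z)^i$, and the sum is the Taylor polynomial of $Z^{-37}$ at $1$. Therefore, for $|Z-1|\le\frac12$,
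\begin{equation}\label{eq:division}
F=\frac{X_{19}^{112}}{X_{11}^{111}}\big(1+O(|Z-1|^{20})\big).
\end{equation}

\begin{lemma}\label{lem:one}
Fix $k\in\Z$. For every sufficiently large real $T$, there is a real $s=T+O(1/T)$ such that $\|\omega s^d\|=O(1/T)$ for all $d\in E_0$ and $G\big((\near{\omega s^d})_{d\in E_0}\big)=k$.
\end{lemma}

\begin{proof}
We choose integers $m_d$ for $d\in E_0$ in turn, moving the real parameter by less each time.

\emph{Step 1: $m_2,m_4,m_6$.} Near $T$, the derivative of $\omega t^d$ is $\asymp T^{d-1}$. So we can choose successively $t_1=T+O(T^{-1})$, $t_2=t_1+O(T^{-3})$ and $t_3=t_2+O(T^{-5})$ such that
\[
m_2=\omega t_1^2-\omega^{-2}T^{-1},\qquad m_4=\omega t_2^4,\qquad m_6=\omega t_3^6
\]
are integers. Whenever $|t-t_3|\le2T^{-6}$, we have
\begin{equation}\label{eq:step1}
\omega t^2=m_2+\omega^{-2}T^{-1}+O(T^{-2}),\quad \omega t^4=m_4+O(T^{-2}),\quad \omega t^6=m_6+O(T^{-1}).
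\end{equation}
Use this at $t=t_3$. The terms $\omega^2t_3^8$ cancel in $m_4^2-m_2m_6$, leaving
\begin{equation}\label{eq:guess}
m_4^2-m_2m_6=\omega^{-1}T^5\big(1+O(T^{-1})\big).
\end{equation}

\emph{Step 2: $m_{11},m_{19}$.} As $t$ runs over $[t_3,t_3+T^{-6}]$, the number $y=\omega t^{11}$ runs over an interval of length $\asymp T^4$. On it, $\omega t^{19}$ equals $\varphi(y)=\omega(y/\omega)^{19/11}$, and $\eta\le\varphi''\le2\eta$ for some $\eta\asymp T^{-3}$.

The differences $\varphi(y+1)-\varphi(y)$ at consecutive integers increase in steps between $\eta$ and $2\eta$. So among the first $O(1/\eta)$ integers of the interval there is $y_0$ with $\varphi(y_0+1)-\varphi(y_0)\in[l,l+2\eta]$ for some $l\in\Z$. From $j$ to $j+1$, the number $\varphi(y_0+j)-lj$ increases by an amount in $[j\eta,2(j+1)\eta]$. It therefore passes an integer within $O(\eta^{-1/2})$ steps, each of size $O(\eta^{1/2})$. Only $O(T^3)$ integers have been used, so all of them lie in the interval.

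This gives $t_4\in[t_3,t_3+T^{-6}]$ and integers $m_{11},m_{19}$ with
\begin{equation}\label{eq:step2}
m_{11}=\omega t_4^{11},\qquad m_{19}=\omega t_4^{19}+O(T^{-3/2}).
\end{equation}

\emph{Step 3: $m_{907}$.} Evaluate $Z$ and $F$ at the five integers chosen so far. By~\eqref{eq:step2}, $m_{19}^2/m_{11}^3=\omega^{-1}T^5(1+O(T^{-1}))$. With~\eqref{eq:guess}, this gives $Z=1+O(T^{-1})$. Since $19\cdot112-11\cdot111=907$, equations~\eqref{eq:division} and~\eqref{eq:step2} show that the integer $F$ satisfies
\[
F=\omega t_4^{907}\big(1+O(T^{-20})\big).
\]
Put $m_{907}=F+k$, and define $s>0$ by $\omega s^{907}=m_{907}$. Then $s=t_4+O(T^{-19})$. Hence $\omega s^{11}=m_{11}+O(T^{-9})$ and $\omega s^{19}=m_{19}+O(T^{-1})$, and~\eqref{eq:step1} holds at $t=s$. Thus $\omega s^d=m_d+O(1/T)$ for all $d\in E_0$, and $G((m_d)_d)=k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $L=1000$, $E=\{dL^j:d\in E_0,\ 0\le j\le m\}$, $G_j=G((X_{dL^j})_{d\in E_0})$ and $D_0=L^{m+1}$. Given a large $T$, let $s_0$ be the number that Lemma~\ref{lem:one} provides for $k_0$ and $T$. For $j=1,\dots,m$, let $s_j$ be the number it provides for $k_j$ and $s_{j-1}^L$. Put $n=\lceil s_m^{D/L^m}\rceil$ and $t=n^{1/D}$.

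The map $y\mapsto y^{L^{m+1}/D}$ is $1$-Lipschitz on $[1,\infty)$, so $t^{L^{m+1}}=s_m^L+O(1)$. Whenever $t^{L^{j+1}}=s_j^L+O(1)$, taking $L$th roots gives
\[
t^{L^j}=s_j+O(s_j^{1-L}).
\]
For $j\ge1$, this is $s_{j-1}^L+O(1)$. By downward induction, the displayed estimate holds for all $j$. For $d\in E_0$ we have $d<L$, and so $\omega t^{dL^j}=\omega s_j^d+O(1/s_j)$. Since $1/s_j=O(1/t)$, the required properties follow from those of the $s_j$. Letting $T\to\infty$ gives infinitely many $n$.
\end{proof}

\subsubsection{From functions to holonomic sequences}

The following argument is a simple case of analytic depoissonization~\cite{JS98}.

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Write $\Phi=\sum_l\omega^l\Phi^{(l)}$, where each $\Phi^{(l)}$ is a polynomial over $\Q$ in $t$ and the $\cos t^d$, $\sin t^d$. Each $\Phi^{(l)}$ is a linear combination of terms $t^je^{i\psi(t)}$ with $\psi\in\Z[t]$. Let $h$ exceed all these $j$ and $\deg\psi$. The rational holonomic sequence $\omega_n=\frac n2\binom{2n}n^216^{-n}$ equals $\omega+O(1/n)$. If $f^{(l)}$ works for $\Phi^{(l)}$, then $\sum_l\omega_n^lf^{(l)}(n)$ works for $\Phi$, because $\Phi^{(l)}(t)=O(n^{1/8})$. So we may assume that $\Phi=\Phi^{(0)}$.

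The entire function $\Phi(w)\exp(w^h)=\sum_kc_kw^k$ is D-finite over $\Q$ and has rational coefficients. The same then holds for $\Psi(x)=D\sum_kc_{Dk}x^k$, which satisfies
\[
\Psi(w^D)=\sum_{\varepsilon^D=1}\Phi(\varepsilon w)\exp((\varepsilon w)^h).
\]
Let $f(n)$ be $n!$ times the coefficient of $x^n$ in $e^x\Psi(x)$. This sequence is rational and holonomic over $\Q$. By Cauchy's formula,
\[
f(n)=\int_{-\pi}^\pi\Psi(ne^{i\theta})J_n(\theta)\,d\theta,\qquad J_n(\theta)=\frac{n!}{2\pi n^n}\exp(ne^{i\theta}-in\theta).
\]
The kernel $J_n$ has integral $1$. By Stirling's formula and $1-\cos\theta\ge\theta^2/5$, it is $O(\sqrt n\,e^{-n\theta^2/5})$.

The function $\Psi(ne^{i\theta})$ is a fixed linear combination of terms
\[
A(\theta)=w^j\exp(w^h+i\psi(w)),\qquad w=\varepsilon te^{i\theta/D},\quad\varepsilon^D=1.
\]
We have $|A'/A|\le ct^h$ for a constant $c$, and so $|A(\theta)-A(0)|\le|A(0)|(e^{ct^h|\theta|}-1)$. For large $n$, the number $\beta=ct^h/\sqrt n$ is at most $1$. Substituting $u=\sqrt n\,\theta$ and using $e^{\beta|u|}-1\le\beta e^{|u|}$, we get
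\[
\int_{-\pi}^\pi A(\theta)J_n(\theta)\,d\theta=A(0)\big(1+O(t^h/\sqrt n)\big).
\]

For $\varepsilon=1$ we have $|A(0)|\le t^h\exp(t^h)$. These terms together contribute $\exp(t^h)(\Phi(t)+O(t^{2h}/\sqrt n))$, and $t^{2h}\le n^{1/4}$. For $\varepsilon\ne1$ we have $\varepsilon^h\ne1$, because $D>h$ is prime. Hence
\[
|A(0)|\le t^h\exp\big(t^h\cos(2\pi/D)+O(t^{h-1})\big)=\exp(t^h)\,O(1/n).\qedhere
\]
\end{proof}

\section{Application}

The following recurrence is covered by Theorems~\ref{thm:third} and~\ref{thm:proc}, but not by the criteria of~\cite{IS26,Ibr25,Hag26}.

\begin{example}
Take $P=-1$ and $Q=1-(x+3)^{-2}$ in~\eqref{eq:third}. For each fixed $x\ge0$, the real root of $\chi$ is less than $1$. By~\eqref{eq:vieta}, it is strictly smaller in modulus than the two non-real roots. Nevertheless $Q\succeq_21=R_P$, so robustly ultimately positive solutions exist. The monomials are $1$, $i^x$ and $(-i)^x$. The group $\TT$ has four elements, and $H$ lies in four planes.

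For the initial values $(1,1,1)$, variation of constants gives
\[
f(n)=1-\sum_{k=0}^{n-3}\gamma(n-3-k)\frac{f(k)}{(k+3)^2},
\]
where $\gamma$ is the sequence $1,1,0,0,\dots$ of period four. By induction, $\frac12\le f(n)\le1$. Thus $\mu(f)>0$, and the procedure halts on this input.
\end{example}

The reduction also gives an undecidable problem in the style of~\cite{Ric68,Lac03}. It uses the constant $\pi$ but no nested sines.

\begin{corollary}
It is undecidable whether a given element of $\Z[\pi,t,\cos t^d,\sin t^d:d\ge1]$ is positive for all sufficiently large real $t$.
\end{corollary}

\begin{proof}
Multiply~\eqref{eq:Phi} by a suitable positive integer and a power of $\pi$, and use~\eqref{eq:sound} and~\eqref{eq:complete}.
\end{proof}

\section{Future work}

The recurrence in Theorem~\ref{thm:undec} has a very large order, which we have not tried to reduce. The least order at which positivity becomes undecidable remains to be found. Our construction needs the phases $n^{d/D}$ and controls only signs. It therefore does not settle positivity for constant coefficients, or the problem of deciding whether a holonomic sequence has a zero. We also leave open whether the Ultimate Positivity Problem is $\Sigma^0_2$-complete.

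We have not implemented the procedure of Theorem~\ref{thm:proc} and claim no complexity bound. It would be useful to know when its asymptotic bounds can be replaced by short inductive certificates such as those of~\cite{IS26,Hag26}.

\end{document}
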